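\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tbg}{\widetilde{\bg}}
\newcommand{\tbv}{\widetilde{\bv}}
\newcommand{\tcN}{\widetilde{\mathcal{N}}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\Sf}{S_{\mathrm{f}}}
\newcommand{\Iw}{\mathrm{I}}
\newcommand{\Iwu}{\mathrm{I}_{\mathrm{u}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Db}{D^{\mathrm{b}}}
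\newcommand{\Kb}{K^{\mathrm{b}}}
\newcommand{\Dmix}{D^{\mathrm{mix}}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Kar}{\mathsf{Kar}}
\newcommand{\BSCoh}{\mathsf{BSCoh}}
\newcommand{\BSBim}{\mathsf{BSBim}}
\newcommand{\BSPar}{\mathsf{BSPar}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\scB}{\mathscr{B}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scF}{\mathscr{F}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\scI}{\mathscr{I}}
\newcommand{\scJ}{\mathscr{J}}
\newcommand{\scL}{\mathscr{L}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
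\newcommand{\sph}{\mathrm{sph}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\sh}[1]{\langle #1 \rangle}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\uHom}{\underline{\Hom}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Two graded realizations of an affine Hecke algebra]{On two graded geometric realizations of an affine Hecke algebra over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a split reductive group and let $\bk$ be a noetherian ring of finite global dimension, for instance $\Z$ or any field. We construct a monoidal equivalence between the following two categorifications of the affine Hecke algebra:
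\begin{itemize}
\item the derived category of $\bG\times\Gm$-equivariant coherent sheaves on the Steinberg variety of $\bG$ over $\bk$;
\item the mixed derived category of Iwahori-equivariant $\bk$-sheaves on the affine flag variety of the Langlands dual group.
\end{itemize}
This is a graded refinement, valid in every characteristic, of an equivalence proved by Bezrukavnikov--Riche in characteristic larger than the Coxeter number. That equivalence, and its integral extension by Dhillon--Taylor, categorify the group algebra of the affine Weyl group; ours retains the Hecke parameter. The proof replaces localization theory by an estimate for torus weights. It also extends the Arkhipov--Bezrukavnikov--Ginzburg equivalence to integral coefficients and bad primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The affine Hecke algebra and its parameter}

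Let $\bG$ be a split reductive group over $\Z$ with Lie algebra $\bg$, and let $G$ be the Langlands dual complex group. Choose a Borel subgroup $\bB\subset\bG$ and a split maximal torus $\bT\subset\bB$, with Weyl group $\Wf$. The group $W=\Wf\ltimes X^*(\bT)$ has a Hecke algebra $\mathcal{H}_W$ over $\Z[v,v^{-1}]$, which can be built from geometry in two ways. The first uses mixed sheaves on the affine flag variety $\Fl_G$, equivariant for an Iwahori subgroup $\Iw$. The second, due to Kazhdan--Lusztig~\cite{kl} and Ginzburg~\cite{cg}, uses $\bG\times\Gm$-equivariant coherent sheaves on the Steinberg variety
\[
\St=\tbg\times_{\bg^*}\tbg,
\]
where $\tbg$ is the Grothendieck resolution. The parameter $v$ records weights in the first construction, and the dilation action of $\Gm$ in the second.

Bezrukavnikov~\cite{be} related the two constructions by an equivalence of categories, for coefficients of characteristic $0$. For coefficients of characteristic $\ell$ larger than the Coxeter number $h$ (larger than $h+1$ in types $\mathbf{E}_7$ and $\mathbf{E}_8$), Bezrukavnikov and Riche~\cite{br} obtained a monoidal equivalence
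\begin{equation}
\label{eqn:br}
\sfD^\wedge_{\Iwu,\Iwu}\cong\Db\Coh^{\bG}(\St^\wedge)
\end{equation}
between a completed category of monodromic sheaves and coherent sheaves on a completed version of $\St$. Dhillon and Taylor~\cite{dt} (see also~\cite{taylor}) have since removed the restrictions on coefficients. Working over $\Z$ in the Betti setting, they identify the universal monodromic affine Hecke category with ind-coherent sheaves on the multiplicative Steinberg stack.

The group $\Gm$ appears in none of these equivalences, which therefore categorify the specialization $\Z[W]$ of $\mathcal{H}_W$. A version retaining $v$ is called for in~\cite[\S 11.1]{be}, and one has been put forward in characteristic $0$ by Ho--Li~\cite{ho-li}. The purpose of this paper is to prove such a version for every $\bG$, over the integers.

\subsection{The equivalence}

Let $\bk$ be a noetherian commutative ring of finite global dimension. Following Achar--Riche~\cite{ar}, we define the mixed derived category $\Dmix_\Iw(\Fl_G,\bk)$ as the bounded homotopy category of $\Iw$-equivariant parity complexes, by which we mean direct summands of sums of Bott--Samelson complexes (see~\S\ref{ss:parity}). It is monoidal under convolution. The cohomological shift of parity complexes induces an autoequivalence $\{1\}$.

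\begin{thm}
\label{thm:main}
For any $\bG$ and $\bk$ there is an equivalence of monoidal triangulated categories
\[
\Dmix_\Iw(\Fl_G,\bk)\simto\Db\Coh^{\bG\times\Gm}(\St_\bk)
\]
which takes $\{1\}$ to the grading shift $\sh{1}$.
\end{thm}

The proof also describes three module categories. Let $\tcN\subset\tbg$ be the Springer resolution, set $\St'=\tcN\times_{\bg^*}\tbg$, and let $\Gr_G$ be the affine Grassmannian. The subscript $(\Iw)$ refers to nonequivariant complexes constructible along $\Iw$-orbits.

\begin{thm}
\label{thm:variants}
For any $\bG$ and $\bk$ there are equivalences of triangulated categories
\begin{align*}
\Dmix_{(\Iw)}(\Fl_G,\bk)&\simto\Db\Coh^{\bG\times\Gm}(\St'_\bk),\\
\Dmix_{\Iw}(\Gr_G,\bk)&\simto\Db\Coh^{\bG\times\Gm}(\tbg_\bk),\\
\Dmix_{(\Iw)}(\Gr_G,\bk)&\simto\Db\Coh^{\bG\times\Gm}(\tcN_\bk),
\end{align*}
each of which takes $\{1\}$ to $\sh{1}$.
\end{thm}

\begin{rmk}
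\begin{enumerate}
\item Forgetting the grading and completing, one recovers~\eqref{eqn:br} from our results and the description of $\sfD^\wedge_{\Iwu,\Iwu}$ in~\cite{br-pt2}; see~\S\ref{ss:degrading}. Conversely, for fields of characteristic larger than $h$ one can presumably extract a graded statement from the proofs in~\cite{br}, or from the related work of Losev~\cite{losev}. Those proofs need a regular weight modulo $\ell$, so they apply neither to $\ell<h$ nor to $\Z$.
\item Theorem~\ref{thm:main} and the theorem of~\cite{dt} do not contain one another. The latter allows arbitrary monodromy, but it concerns the multiplicative Steinberg variety, which has no dilation action. We do not use it.
\item The last equivalence in Theorem~\ref{thm:variants} is due to Arkhipov--Bezrukavnikov--Ginzburg~\cite{abg} in characteristic $0$. In good characteristic it is due to Achar--Rider~\cite{arider} and Mautner--Riche~\cite{mr}, and~\cite{mr} also contains the second equivalence in that case. To our knowledge both are new at bad primes and over $\Z$.
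\item The paper~\cite{br} involves a third category, made of Harish-Chandra bimodules with regular integral central character. No such character exists when $\ell<h$, and we do not discuss this category.
\end{enumerate}
\end{rmk}

\subsection{Weights at fixed points}

As in~\cite{br}, we follow the method of Soergel~\cite{soergel}: both sides are homotopy categories of additive categories, and these are compared through bimodules. The essential point is that Bott--Samelson objects on the coherent side have no extensions in nonzero degrees. In~\cite{br} this is checked on Harish-Chandra bimodules, which is why the Coxeter number appears there.

We prove this vanishing directly over $\Z$. An equivariant sheaf on $\St$ defines a $\bB$-equivariant sheaf on $\tbg$, and we look at the $\bT$-weights of its derived fibers at the fixed points of the zero section. A computation on $\bbP^1$ shows that nonpositivity of these weights is preserved by the finite braid group, and keeps track of the weight $0$. This gives the braid relations, and then the desired vanishing.

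Conditions of this kind are familiar from window categories~\cite{halpern} and from stable envelopes, which were related to the braid group action by Su--Zhao--Zhong~\cite{szz}. Our passage from $\Wf$ to $W$ through a dominant line bundle adapts an argument from Bezrukavnikov's construction of the exotic t-structure~\cite{bez-tilting}.

\subsection{Soergel bimodules}

We use the bimodules of Abe~\cite{abe}. Coherent sheaves were related to Soergel bimodules, by restriction to a Kostant section, by Dodd~\cite{dodd} and in good characteristic in~\cite{mr,br-Hecke}. Over $\Z$ we replace this section by a quotient stack $\cK$ over $\bg^*/(\bG\times\Gm)$. We never need to describe $\cK$. It is enough to know its preimage in the Grothendieck resolution, and this is the same in all characteristics.

\subsection{Contents}

Section~\ref{sec:conv} sets up convolution and treats rank one. Section~\ref{sec:weights} contains the weight estimates, which are applied to braid objects in Section~\ref{sec:braid}. Section~\ref{sec:bimod} compares both sides with bimodules. The theorems are proved in Section~\ref{sec:equiv}.

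\subsection{Some conventions}

Pullbacks, pushforwards, fibers and tensor products of complexes are derived. We identify $\Gm$-modules with graded modules and set $M\sh{1}_n=M_{n+1}$. We write
\[
\uHom(M,N)=\bigoplus_{n\in\Z}\Hom(M,N\sh{n}),
\]
and similarly $R\uHom$. For a complex $V$ of $\bT$-modules, $V_\mu$ is its component of weight $\mu$, and $\mu$ is a \emph{weight of $V$} if $V_\mu$ is not acyclic. The idempotent completion of the additive hull of a preadditive category $\mathsf{B}$ is denoted $\Kar(\mathsf{B})$. A \emph{thick} subcategory is a triangulated subcategory closed under direct summands.

\section{Convolution}
\label{sec:conv}

\subsection{Notation}
\label{ss:notation}

Schemes are over $\Z$ unless otherwise stated. Let $\bU$ be the unipotent radical of $\bB$ and $\bU^+$ its opposite. Set $\bX=X^*(\bT)$, let $\fR\subset\bX$ be the root system, and take as positive roots the weights of $\bg/\bb$. We write $\lambda\leq\mu$ if $\mu-\lambda$ is a (possibly empty) sum of positive roots. Let $\Sf\subset\Wf$ be the set of simple reflections. To $s\in\Sf$ correspond a simple root $\alpha_s$ and a minimal parabolic subgroup $\bP_s\supset\bB$.

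The translation by $\lambda\in\bX$ is denoted $t_\lambda\in W$. Let $S\supset\Sf$ be the set of reflections in the walls of the alcove defined by $0<\langle-,\alpha^\vee\rangle<1$ for $\alpha>0$. We write $|w|$ for the length of $w\in W$, and $\Omega$ for the subgroup of elements of length $0$.

Our arguments apply equally to the adjoint representation, which need not be isomorphic to $\bg^*$. So let $\bv$ be either $\bg^*$ or $\bg$, with weight decomposition
\[
\bv=\bh\oplus\bigoplus_{\alpha\in\fR}\Z v_\alpha .
\]
We let $z\in\Gm$ act on $\bv$ by $z^{-2}$, so that linear functions have degree $2$. Set $R=\scO(\bh)$, and let $Q$ be its field of fractions. For $\alpha\in\fR$, let $a_\alpha\in\bh^*$ be the differential of $\alpha^\vee$ if $\bv=\bg^*$, and of $\alpha$ if $\bv=\bg$. This is a nonzero element of $R$, and $r-s_\alpha(r)\in a_\alpha R$ for $r\in R$. If $s\in S$ has image $s_\beta$ in $\Wf$ with $\beta>0$, we set $a_s=a_\beta$.

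Set $\bv_\bB=\bh\oplus\bigoplus_{\alpha<0}\Z v_\alpha$ and $\bv_s=\bv_\bB\oplus\Z v_{\alpha_s}$. These are stable under $\bB$ and $\bP_s$ respectively, and the projection $\bv_\bB\to\bh$ is $\bB$-invariant. Let $\alpha$ be a simple root and $u_\alpha$ the corresponding root homomorphism. For suitable signs of $v_{\pm\alpha}$, the usual formulas for $\mathrm{SL}_2$ show the following: if $\xi\in\bv_\bB$ has components $h\in\bh$ and $yv_{-\alpha}$, then
\begin{equation}
\label{eqn:sl2}
\text{the $v_\alpha$-coordinate of $u_\alpha(c)^{-1}\xi$ is }\ c\,(a_\alpha(h)-cy).
\end{equation}

Choose a central isogeny onto $\bG$ whose source is the product of a split torus and a simply connected semisimple group. \emph{Until~\S\ref{ss:isogeny} we replace $\bG$ by this cover, without changing $\bv$.} This enlarges $\bX$, $W$ and $\Omega$, but does not affect the schemes introduced below.

\subsection{The Steinberg scheme}
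\label{ss:steinberg}

Set
\[
\tbv=\bG\times^\bB\bv_\bB\subset\bv\times\bG/\bB,\qquad
\tbv_s=\bG\times^{\bP_s}\bv_s,\qquad \St=\tbv\times_\bv\tbv .
\]
There is a natural morphism $\tbv\to\bh$. We regard $\St$ as a scheme over $\bh$ through its first projection $p_1$.

The morphism $\pi_s:\tbv\to\tbv_s$ factors through the $\bbP^1$-bundle $\bG\times^\bB\bv_s\to\tbv_s$. Since $\bv_s/\bv_\bB$ has weight $\alpha_s$, the scheme $\tbv$ is a divisor in this bundle, with ideal sheaf
\begin{equation}
\label{eqn:ideal}
\scO(-\alpha_s)\sh{-2}=\Omega^1\sh{-2},
\end{equation}
where $\Omega^1$ is the relative cotangent sheaf.

For $w\in\Wf$ set $\bB_w=\bB\cap w\bB w^{-1}$. The preimage in $\St$ of the $\bG$-orbit of $(\bB,w\bB)$ is
\[
\St_w=\bG\times^{\bB_w}(\bv_\bB\cap w\bv_\bB),
\]
which is smooth over $\bh$ of relative dimension $\#\fR$. Since $\St$ is cut out in $\tbv\times\tbv$ by $\mathrm{rk}(\bv)$ equations, it is a relative complete intersection over $\bh$. Hence it is flat over $\bh$ and agrees with the derived fiber product.

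We have $\St=\bG\times^\bB Z$ with $Z=\bv_\bB\times_\bv\tbv$. The second projection is a regular closed immersion
\[
\iota:Z\hookrightarrow\tbv
\]
with conormal bundle $\scO_Z\otimes(\bv/\bv_\bB)^*$.

\subsection{Convolution of kernels}
\label{ss:conv}

Let $\cX\to\cY$ be a schematic, quasi-compact and separated morphism of derived stacks. The stable $\infty$-category $\QCoh(\cX\times_\cY\cX)$ is monoidal and acts on $\QCoh(\cX)$, by the formulas
\[
\scF\star\scF'=p_{13*}(p_{12}^*\scF\otimes p_{23}^*\scF'),\qquad
\scF\star\scG=p_{1*}(\scF\otimes p_2^*\scG).
\]
These structures are compatible with derived base change along any $\cY'\to\cY$. For affine $\cY$ this is~\cite[Corollary~4.10 and \S 5.2]{bzfn}, and the general case follows by taking the limit over affine schemes mapping to $\cY$. As in any stable monoidal $\infty$-category, the objects having left and right duals are closed under extensions, and passing to duals preserves distinguished triangles.

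We take $\cX=\tbv/(\bG\times\Gm)$ and $\cY=\bv/(\bG\times\Gm)$. By~\cite[Theorem~C.1]{hnr} and~\cite[Corollary~2.11]{arinkin-bezrukavnikov}, the subcategories of bounded coherent complexes are enhancements of
\[
\sfC=\Db\Coh^{\bG\times\Gm}(\St)\qquad\text{and}\qquad\sfM=\Db\Coh^{\bG\times\Gm}(\tbv).
\]
They are stable under convolution. Indeed, after pushforward to $\tbv\times\tbv$ the product becomes the usual composition of kernels on a regular scheme, with supports proper over both factors. The same holds over any $\bk$ as in the introduction.

For $\lambda\in\bX$, let $\scL_\lambda\in\sfC$ be the pushforward under the diagonal of the line bundle $\scO(\lambda)$ attached to the $\bB$-module $\Z_\lambda$. Left (resp.\ right) convolution with $\scL_\lambda$ is the tensor product with $p_1^*\scO(\lambda)$ (resp.\ $p_2^*\scO(\lambda)$). The unit object is $\one=\scL_0$. We write $\scO$ for $\scO_{\tbv}\in\sfM$.

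\subsection{Kernels attached to simple reflections}
\label{ss:kernels}

The objects below come from~\cite{riche,br-Baff}. We give proofs because the generality we need is not covered there.

Let $s\in\Sf$ and $\alpha=\alpha_s$. Choose coordinates on $\bP_s/\bB$ such that $u_\alpha(c)\bB=[1:c]$. By~\eqref{eqn:sl2}, the scheme $Y_s=\tbv\times_{\tbv_s}\tbv$ is defined in $\bG\times^\bB(\bv_\bB\times\bP_s/\bB)$ by the equation
\begin{equation}
\label{eqn:Ys}
c_1\,(c_0\,a_\alpha(h)-c_1y)=0 .
\end{equation}
In particular it is a Cartier divisor, and agrees with the derived fiber product. The first factor defines the diagonal $D\cong\tbv$, and the second defines a divisor $Y'_s$. Set
\[
\scB_s=\scO_{Y_s}\sh{1},\qquad\nabla_s=\scO_{Y_s'}\sh{1},\qquad\Delta_s=\scO_{Y_s'}(-D)\sh{1}.
\]
Since $Y'_s\cap D$ is defined in $D$ by the invariant function $a_\alpha$, which has degree $2$, we have distinguished triangles
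\begin{equation}
\label{eqn:triangles}
\Delta_s\to\scB_s\to\one\sh{1}\xrightarrow{[1]},\qquad
\one\sh{-1}\to\scB_s\to\nabla_s\xrightarrow{[1]}.
\end{equation}
By base change, for $\scF\in\sfC$ we have
\begin{equation}
\label{eqn:pushpull}
\scF\star\scB_s\cong(\id\times\pi_s)^*(\id\times\pi_s)_*\scF\sh{1},
\end{equation}
and the morphism $\scF\star\scB_s\to\scF\sh{1}$ is the counit of adjunction.

\begin{lem}
\label{lem:rank-one}
\begin{enumerate}
\item\label{it:r1} We have $\Delta_s\star\scO\cong\scO\sh{-1}$ and $\nabla_s\star\scO\cong\scO\sh{1}$.
\item\label{it:r2} We have $\Delta_s\star\nabla_s\cong\one\cong\nabla_s\star\Delta_s$.
\item\label{it:r3} If $\langle\lambda,\alpha^\vee\rangle=0$, then $\scL_\lambda\star\nabla_s\cong\nabla_s\star\scL_\lambda$. If $\langle\lambda,\alpha^\vee\rangle=1$, then $\scL_\lambda\cong\nabla_s\star\scL_{\lambda-\alpha}\star\nabla_s$.
\end{enumerate}
\end{lem}

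\begin{proof}
\eqref{it:r1} The divisor $Y_s'$ has relative degree $1$ in a $\bbP^1$-bundle over $\tbv$, so $p_{1*}\scO_{Y'_s}=\scO$. By~\eqref{eqn:ideal} there is a triangle $\scO\to p_{1*}\scO_{Y_s}\to\scO\sh{-2}\xrightarrow{[1]}$. Restriction to $D$ is a retraction of its first morphism, so $p_{1*}\Delta_s\cong\scO\sh{-1}$.

\eqref{it:r2} Let $\scJ=\Delta_s\sh{-1}$ be the ideal of $D$ in $Y_s$. By~\eqref{eqn:Ys}, the ideals of $D$ and of $Y'_s$ in $\scO_{Y_s}$ are annihilators of each other. The exchange of the two factors of $\St$ therefore preserves $\Delta_s$ and $\nabla_s$. It reverses convolution, so it suffices to prove the first isomorphism.

By~\eqref{eqn:pushpull} and~\eqref{it:r1}, $\Delta_s\star\scB_s$ is the sheaf $p_1^*p_{1*}\Delta_s\sh{1}\cong\scO_{Y_s}$ on $Y_s$. Hence there is a triangle
\[
\scJ\xrightarrow{f}\scO_{Y_s}\to\Delta_s\star\nabla_s\xrightarrow{[1]}.
\]
The image of $f$ is killed by the ideal of $Y'_s$, so it lies in $\scJ$. Thus $f$ is an endomorphism of a line bundle on $Y_s'$, given by an element $m$ of $\Gamma(Y'_s,\scO)^{\Gm}=\Gamma(\tbv,\scO)^{\Gm}=\Z$. If $C$ is the cone of $m:\Z\to\Z$, we obtain a triangle
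\[
C\otimes\scJ\to\Delta_s\star\nabla_s\to\one\xrightarrow{[1]}.
\]
Apply $(-)\star\scO$ and take the fiber at $(0,\bB)$. By~\eqref{it:r1} this gives a triangle $C\sh{-2}\to\Z\to\Z\xrightarrow{[1]}$ of complexes of graded groups. Its component of degree $2$ shows that $C=0$.

\eqref{it:r3} Consider $\bG/\bB\times_{\bG/\bP_s}\bG/\bB$. In the first case the two pullbacks of $\scO(\lambda)$ to this scheme agree. In the second case the ideal of the diagonal is $\scO(-\lambda)\boxtimes\scO(\lambda-\alpha)$, because both line bundles have degree $-1$ on the fibers of the first projection and restrict to $\scO(-\alpha)$ on the diagonal. Hence $\Delta_s\cong\scL_{-\lambda}\star\nabla_s\star\scL_{\lambda-\alpha}$, and we conclude by~\eqref{it:r2}.
\end{proof}

\section{Weights at fixed points}
\label{sec:weights}

\subsection{Statements}

For $\scF\in\sfC$ set $\overline{\scF}=\iota_*(\scF_{|Z})$. This is a $\bB\times\Gm$-equivariant perfect complex on $\tbv$. For $x\in\Wf$, let $\Fib_x(\scF)$ be its fiber at the point $(0,x\bB)$, a bounded complex of finitely generated $\bT\times\Gm$-modules. We set
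\[
\Theta_x(\scF)=\Fib_x(\scF)_0 .
\]
Let $\sfC^-\subset\sfC$ be the triangulated subcategory of objects $\scF$ such that, for every $x$, all weights of $\Fib_x(\scF)$ are $\leq0$.

For instance, $\overline{\one}$ is the structure sheaf of the fiber of $\tbv$ over the base point of $\bG/\bB$. So $\Fib_x(\one)=0$ for $x\neq e$, and the cohomology of $\Fib_e(\one)$ is the exterior algebra of $(\bg/\bb)^*$. Thus
\begin{equation}
\label{eqn:theta-one}
\one\in\sfC^-,\qquad\Theta_e(\one)=\Z,\qquad\Theta_x(\one)=0\ \text{ for }x\neq e.
\end{equation}
The rest of this section proves the following two propositions.

\begin{prop}
\label{prop:recursion}
Let $\scF\in\sfC^-$ and $s\in\Sf$. Then $\scF\star\scB_s$, $\scF\star\Delta_s$ and $\scF\star\nabla_s$ belong to $\sfC^-$. Moreover, for $x\in\Wf$ with $x<xs$:
\begin{enumerate}
\item\label{it:rec1} $\Theta_x(\scF\star\Delta_s)\cong\Theta_{xs}(\scF)\sh{-1}$;
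\item\label{it:rec2} if $\Theta_{xs}(\scF)=0$, then $\Theta_{xs}(\scF\star\Delta_s)\cong\Theta_x(\scF)\sh{1}$.
\end{enumerate}
\end{prop}

\begin{prop}
\label{prop:hom}
Let $\scF\in\sfC^-$.
\begin{enumerate}
\item\label{it:hom1} If $\lambda\not\leq0$, then $R\uHom(\scF,\scL_\lambda)=0$.
\item\label{it:hom2} We have $R\uHom(\scF,\one)=0$ if and only if $\Theta_e(\scF)=0$.
\item\label{it:hom3} If $\Theta_e(\scF)\cong\Z$, then $R\uHom(\scF,\one)\cong R$ as a complex of graded $R$-modules.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:recursion}}

Fix $x<xs$, so that $\beta=x(\alpha_s)$ is a positive root. Consider the line $\bbP=x\bP_s/\bB$ in the zero section of $\tbv$. Its fixed points are $0=x\bB$ and $\infty=xs\bB$, and it has a coordinate $t$ of weight $-\beta$ with divisor $[0]-[\infty]$.

\begin{lem}
\label{lem:P1}
Let $\scG$ be a $\bT\times\Gm$-equivariant perfect complex on $\bbP$, with fibers $\scG|_0$ and $\scG|_\infty$, and let $\mu\in\bX$. Then $R\Gamma(\bbP,\scG)_\mu$ has a finite filtration with subquotients
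\[
(\scG|_0)_{\mu+n\beta}\quad(n\geq0)\qquad\text{and}\qquad(\scG|_\infty)_{\mu+n\beta}[-1]\quad(n\geq1),
\]
almost all of which vanish.
\end{lem}

\begin{proof}
Multiplication by $t^N$ identifies $\scG\otimes\Z_{-N\beta}$ with $\scG(N[\infty]-N[0])$. As $R\Gamma(\bbP,\scG)$ has finitely many weights, the cohomology of the latter complex has no component of weight $\mu$ for $N\gg0$. Now consider the morphisms
\[
\scG\leftarrow\scG(-N[0])\to\scG(N[\infty]-N[0]).
\]
The cone of the left one is filtered by the $\scG|_0\otimes\Z_{-n\beta}$ with $0\leq n<N$. The cone of the right one is filtered by the $\scG|_\infty\otimes\Z_{-n\beta}$ with $1\leq n\leq N$.
\end{proof}

Let $C$ be the derived fiber of $\pi_s$ over $(0,x\bP_s)$. By~\eqref{eqn:pushpull} and base change we have $\overline{\scF\star\scB_s}\cong\pi_s^*\pi_{s*}\overline{\scF}\sh{1}$, and therefore
\begin{equation}
\label{eqn:fib-Bs}
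\Fib_x(\scF\star\scB_s)\cong R\Gamma(C,\overline{\scF}_{|C})\sh{1}\cong\Fib_{xs}(\scF\star\scB_s).
\end{equation}
The morphism from the left-hand side to $\Fib_x(\scF)\sh{1}$ is restriction to the point $0$.

By~\eqref{eqn:ideal}, $C$ is the derived zero locus in $\bbP$ of the zero morphism $\Omega^1_\bbP\sh{-2}\to\scO_\bbP$. Truncation gives a triangle of $\scO_C$-modules
\[
\Omega_\bbP^1\sh{-2}[1]\to\scO_C\to\scO_\bbP\xrightarrow{[1]}.
\]
Set $\scG=\overline{\scF}_{|\bbP}$, so that $\scG|_0=\Fib_x(\scF)$ and $\scG|_\infty=\Fib_{xs}(\scF)$. Restriction from $C$ to $0$ factors through $\bbP$, so the octahedral axiom gives a triangle
\begin{equation}
\label{eqn:key}
R\Gamma(\bbP,\scG\otimes\Omega^1_\bbP)\sh{-1}[1]\to\Fib_x(\scF\star\Delta_s)\to R\Gamma(\bbP,\scG(-[0]))\sh{1}\xrightarrow{[1]}.
\end{equation}

The fibers of $\Omega^1_\bbP$ at $0$ and $\infty$ have weights $-\beta$ and $\beta$, and those of $\scO(-[0])$ have weights $-\beta$ and $0$. Apply Lemma~\ref{lem:P1} to the outer terms of~\eqref{eqn:key}. We find that $\Fib_x(\scF\star\Delta_s)_\mu$ has a finite filtration in which one subquotient is
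\[
\Fib_{xs}(\scF)_\mu\sh{-1},
\]
and all the others are shifts of $\Fib_x(\scF)_{\mu+n\beta}$ or $\Fib_{xs}(\scF)_{\mu+n\beta}$ with $n\geq1$.

If $\mu\not\leq0$, then $\mu+n\beta\not\leq0$ for all $n\geq0$, and all subquotients vanish. So the weights of $\Fib_x(\scF\star\Delta_s)$ are $\leq0$. By~\eqref{eqn:triangles} and~\eqref{eqn:fib-Bs}, the same holds for the fibers of $\scF\star\scB_s$ at $x$ and at $xs$. Hence $\scF\star\scB_s\in\sfC^-$, and the other two objects belong to $\sfC^-$ by~\eqref{eqn:triangles}.

If $\mu=0$, only the displayed subquotient survives, which proves~\eqref{it:rec1}. Finally, if $\Theta_{xs}(\scF)=0$, then~\eqref{it:rec1}, \eqref{eqn:triangles} and~\eqref{eqn:fib-Bs} give
\[
\Theta_{xs}(\scF\star\Delta_s)\cong\Theta_{xs}(\scF\star\scB_s)\cong\Theta_x(\scF\star\scB_s)\cong\Theta_x(\scF)\sh{1},
\]
which proves~\eqref{it:rec2}.\qed

\subsection{Proof of Proposition~\ref{prop:hom}}

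We will use the following classical fact.

\begin{lem}
\label{lem:B-coh}
Let $w\in\Wf$, and let $V$ be a bounded below complex of $\bB_w$-modules with no weight $<0$. Then restriction to $\bT$ gives an isomorphism $R\Gamma(\bB_w,V)\simto V_0$.
\end{lem}

\begin{proof}
We may assume that $V$ is a module. Let $J$ be the augmentation ideal in the coordinate ring of the unipotent radical of $\bB_w$. Then $R\Gamma(\bB_w,V)$ is the component of weight $0$ of the normalized Hochschild complex, whose terms are $V\otimes J^{\otimes n}$. All weights of $J$ are $>0$, so only $n=0$ contributes.
\end{proof}

Let $j:\bv_\bB\hookrightarrow Z$ be the fiber over the base point. Set $E=\scO(\bv_\bB)$ and $N=j^*(\scF_{|Z})$. This is a bounded above complex of $\bB\times\Gm$-equivariant $E$-modules with finitely generated cohomology. Let $M=\Z\otimes_EN$ be its fiber at the origin.

\emph{Step 1: the weights of $M$ are $\leq0$, and $M_0\cong\Theta_e(\scF)$.} Since $\iota$ is a regular immersion, the cocone of the counit $\iota^*\iota_*(\scF_{|Z})\to\scF_{|Z}$ has a finite filtration with subquotients $\scF_{|Z}\otimes\bigwedge^i(\bv/\bv_\bB)^*[i]$, $i\geq1$. Taking fibers, we obtain a triangle
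\[
M'\to\Fib_e(\scF)\to M\xrightarrow{[1]}
\]
in which $M'$ is filtered by grading shifts of complexes $M\otimes\Z_{-\gamma}[i]$ with $\gamma>0$ and $i\geq1$.

Suppose that $H^n(M)_\mu\neq0$ for some $\mu\not\leq0$, and choose such a pair with $n$ maximal. Since $\mu+\gamma\not\leq0$, maximality gives $H^{n+1}(M')_\mu=0$. We also have $H^n(\Fib_e(\scF))_\mu=0$, which contradicts the long exact sequence. So the weights of $M$ are $\leq0$. Those of $M'$ are then $<0$, and $M_0\cong\Theta_e(\scF)$.

\emph{Step 2: reduction to $R$-modules.} Set $V=R\Hom_E(N,E)$. By adjunction,
\[
R\uHom(\scF,\scL_\lambda)\cong R\Gamma(\bB,V\otimes\Z_\lambda).
\]
We have $E=R\oplus E_+$, where the ideal $E_+$ has weights $>0$. Let $\mathfrak m\subset E$ be the ideal of the origin, and filter $E$ and $E_+$ by their intersections with the powers of $\mathfrak m$. For a subquotient $L$ we have $R\Hom_E(N,L)=R\Hom_\Z(M,L)$. In a given cohomological degree and $\Gm$-degree, only finitely many steps of the filtration matter, because $N$ has a bounded above resolution by finitely generated graded free modules.

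Step~1 now shows that the weights of $V$ are $\geq0$, and that those of $R\Hom_E(N,E_+)$ are $>0$. If $\lambda\not\leq0$, then $V\otimes\Z_\lambda$ has no weight $\leq0$, and Lemma~\ref{lem:B-coh} gives~\eqref{it:hom1}. For $\lambda=0$ it gives
\[
R\uHom(\scF,\one)\cong V_0\cong R\Hom_E(N,E/E_+)_0\cong R\Hom_R(P,R),
\]
where $P=(E/E_+\otimes_EN)_0$. By Step~1 we have $\Z\otimes_RP\cong\Theta_e(\scF)$.

\emph{Step 3: conclusion.} Let $P'$ be any complex of graded $R$-modules with finitely generated cohomology modules. If $H^n(P')\neq0$, then $H^n(\Z\otimes_RP')\neq0$: this follows from the graded Nakayama lemma by killing the variables of $R$ one at a time. Hence $P$ is bounded, thus perfect, and it vanishes if and only if $\Theta_e(\scF)$ does. This proves~\eqref{it:hom2}. If $\Theta_e(\scF)\cong\Z$, then $P$ is a cyclic module generated in degree $0$. The surjection $R\to P$ becomes an isomorphism after applying $\Z\otimes_R(-)$, so it is one. This proves~\eqref{it:hom3}.\qed

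\section{Braid objects}
\label{sec:braid}

\subsection{Braid relations}

Let $\sfC_{\mathrm f}\subset\sfC$ be the triangulated subcategory generated by the grading shifts of the products $\scB_{s_1}\star\cdots\star\scB_{s_n}$ with $n\geq0$ and $s_i\in\Sf$. It is monoidal. By~\eqref{eqn:triangles} it contains $\Delta_s$ and $\nabla_s$ for $s\in\Sf$, and it is also generated by the shifts of the products of the $\nabla_s$. By~\eqref{eqn:theta-one} and Proposition~\ref{prop:recursion}, it is contained in $\sfC^-$.

We say that $\scF\in\sfC_{\mathrm f}$ has \emph{type} $w\in\Wf$ if $\Theta_w(\scF)\cong\Z\sh{|w|}$ and $\Theta_x(\scF)=0$ for $x\neq w$.

\begin{lem}
\label{lem:type}
Let $\scF\in\sfC_{\mathrm f}$.
\begin{enumerate}
\item\label{it:type1} Let $w\in\Wf$ and $s\in\Sf$ with $w<ws$. Then $\scF$ has type $w$ if and only if $\scF\star\Delta_s$ has type $ws$.
\item\label{it:type2} The object $\scF$ has type $e$ if and only if $\scF\cong\one$.
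\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:type1} In view of Proposition~\ref{prop:recursion}\eqref{it:rec1}, either condition implies that $\Theta_{xs}(\scF)$ and $\Theta_x(\scF\star\Delta_s)$ vanish whenever $x<xs$. The claim then follows from Proposition~\ref{prop:recursion}\eqref{it:rec2}.

\eqref{it:type2} One implication is~\eqref{eqn:theta-one}. Suppose that $\scF$ has type $e$. By Proposition~\ref{prop:hom}\eqref{it:hom3}, both $R\uHom(\one,\one)$ and $R\uHom(\scF,\one)$ are isomorphic to $R$. Let $f:\scF\to\one$ be a generator of the latter, and let $\scG$ be its cone. Then $R\uHom(\scG,\one)=0$, so $\Theta_e(\scG)=0$ by Proposition~\ref{prop:hom}\eqref{it:hom2}. Hence $\Theta_x(\scG)=0$ for all $x$. By Proposition~\ref{prop:recursion} this property is preserved by right convolution with any $\Delta_s$. Using Proposition~\ref{prop:hom}\eqref{it:hom2} again, we obtain
\[
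R\uHom(\scG,\nabla_{s_1}\star\cdots\star\nabla_{s_n})\cong R\uHom(\scG\star\Delta_{s_n}\star\cdots\star\Delta_{s_1},\one)=0
\]
for every word in $\Sf$. So $\scG$ is left orthogonal to $\sfC_{\mathrm f}$, which contains it. Thus $\scG=0$.
\end{proof}

Let $\Br_W$ be the group with generators $T_w$ ($w\in W$) and relations $T_xT_y=T_{xy}$ when $|xy|=|x|+|y|$. We use its Bernstein presentation (see~\cite[\S 1.1]{br-Baff}). The generators are the $T_s$ ($s\in\Sf$) and elements $\theta_\lambda$ ($\lambda\in\bX$), where $\theta_\lambda=T_{t_\lambda}$ for dominant $\lambda$. The relations are the braid relations for $\Sf$, together with
\begin{gather*}
\theta_\lambda\theta_\mu=\theta_{\lambda+\mu},\qquad
T_s\theta_\lambda=\theta_\lambda T_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=0,\\
\theta_\lambda=T_s\theta_{\lambda-\alpha_s}T_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=1 .
\end{gather*}
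In~\cite{br-Baff} the corresponding action on $\tbg$ is constructed after inverting $2$ in type $\mathbf F_4$ and $3$ in type $\mathbf G_2$. The next statement removes these restrictions.

\begin{prop}
\label{prop:braid}
There is a homomorphism $b\mapsto\scI_b$ from $\Br_W$ to the group of isomorphism classes of invertible objects of $\sfC$ such that $\scI_{T_s}=\nabla_s$ for $s\in\Sf$ and $\scI_{\theta_\lambda}=\scL_\lambda$ for $\lambda\in\bX$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:rank-one}, only the braid relations for $\Sf$ remain to be checked. Let $s_1\cdots s_n$ and $s'_1\cdots s'_n$ be reduced expressions for $w\in\Wf$, and set
\[
\scF=\Delta_{s_1}\star\cdots\star\Delta_{s_n}\star\nabla_{s'_n}\star\cdots\star\nabla_{s'_1}.
\]
By Lemma~\ref{lem:type}\eqref{it:type1}, the object $\scF\star\Delta_{s'_1}\star\cdots\star\Delta_{s'_n}\cong\Delta_{s_1}\star\cdots\star\Delta_{s_n}$ has type $w$. The same lemma, read backwards, shows that $\scF$ has type $e$. Hence $\scF\cong\one$. So the $\Delta_s$ satisfy the braid relations, and so do their inverses.
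\end{proof}

For $w\in W$ we set $\nabla_w=\scI_{T_w}$, and let $\Delta_w$ be the inverse of $\nabla_{w^{-1}}$. Then $\Delta_x\star\Delta_y\cong\Delta_{xy}$ when lengths add.

Let $s\in S\smallsetminus\Sf$, and write $s=t_\beta s_\beta$ with $\beta\in\fR$. By the convention of~\S\ref{ss:notation} there is $\lambda\in\bX$ with $\langle\lambda,\beta^\vee\rangle=1$, and then $s=t_\lambda s_\beta t_{-\lambda}$. Hence $sy=ys'$ for some $y\in W$ and $s'\in\Sf$. Replacing $y$ by $ys'$ if necessary, we may assume that $|ys'|>|y|$, so that $T_sT_y=T_yT_{s'}$. We fix such a choice and, as in~\cite{br}, we set
\begin{equation}
\label{eqn:affine-Bs}
\scB_s=\nabla_y\star\scB_{s'}\star\Delta_{y^{-1}}.
\end{equation}
The triangles~\eqref{eqn:triangles} now exist for every $s\in S$.

\subsection{\texorpdfstring{$\mathrm{Ext}$}{Ext}-vanishing}
\label{ss:vanishing}

\begin{prop}
\label{prop:orthogonality}
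\begin{enumerate}
\item\label{it:orth1} We have $R\uHom(\one,\one)=R$, and $R\uHom(\Delta_w,\one)=0$ for $w\in W\smallsetminus\{e\}$.
\item\label{it:orth2} We have $R\uHom(\scO,\scO)=R$, and $R\uHom(\Delta_w\star\scO,\scO)=0$ for $w\in W\smallsetminus\Wf$. For $w\in\Wf$ we have $\Delta_w\star\scO\cong\scO\sh{-|w|}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $w\in\Wf$, then $\Delta_w$ has type $w$, and~\eqref{it:orth1} follows from Proposition~\ref{prop:hom}. The last claim in~\eqref{it:orth2} follows from Lemma~\ref{lem:rank-one}\eqref{it:r1}. Moreover, by Lemma~\ref{lem:B-coh} the complex
\[
R\uHom(\scO,\scO(\lambda))=R\Gamma(\bB,\scO(\bv_\bB)\otimes\Z_\lambda)
\]
is $R$ if $\lambda=0$, and vanishes if $\lambda\not\leq0$.

Now let $w\notin\Wf$. Then $w^{-1}\in\Wf t_\lambda\Wf$ for a nonzero dominant weight $\lambda$, and such a weight satisfies $\lambda\not\leq0$. For $s\in\Sf$ and $y\in W$ we have $T_{sy}=T_s^{\pm1}T_y$ and $T_{ys}=T_yT_s^{\pm1}$. Hence $T_{w^{-1}}=b\,\theta_\lambda\,c$ with $b,c$ in the subgroup generated by the $T_s$ ($s\in\Sf$). Therefore
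\[
R\uHom(\Delta_w,\one)\cong R\uHom(\one,\nabla_{w^{-1}})\cong R\uHom(\scI_{b^{-1}c^{-1}},\scL_\lambda).
\]
This vanishes by Proposition~\ref{prop:hom}\eqref{it:hom1}, because $\scI_{b^{-1}c^{-1}}\in\sfC_{\mathrm f}$. Similarly,
\[
R\uHom(\Delta_w\star\scO,\scO)\cong R\uHom(\scI_{b^{-1}}\star\scO,\scL_\lambda\star\scI_c\star\scO).
\]
By Lemma~\ref{lem:rank-one}\eqref{it:r1} this is a grading shift of $R\uHom(\scO,\scO(\lambda))=0$.
\end{proof}

Let $\BSCoh\subset\sfC$ be the strictly full monoidal subcategory generated by the objects $\scB_s$ ($s\in S$), $\Delta_\omega$ ($\omega\in\Omega$) and $\one\sh{n}$ ($n\in\Z$). By~\eqref{eqn:triangles} its objects have left and right duals. Let $\BSCoh_\sph\subset\sfM$ be the full subcategory of objects $\scB\star\scO$ with $\scB\in\BSCoh$. We call an object of $\sfC$ \emph{$\Delta$-filtered} if it is an iterated extension of objects $\Delta_w\sh{n}$.

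\begin{lem}
\label{lem:filtered}
Any product of objects of $\BSCoh$ and of their duals is $\Delta$-filtered.
\end{lem}

\begin{proof}
Duality exchanges the two triangles in~\eqref{eqn:triangles}, so each dual of $\scB_s$ fits into two triangles of the same form. Let $\scB$ be $\scB_s$ or one of its duals. If $ws>w$, the first triangle shows that $\Delta_w\star\scB$ is an extension of $\Delta_w\sh{1}$ by $\Delta_{ws}$. If $ws<w$, the second shows that it is an extension of $\Delta_{ws}$ by $\Delta_w\sh{-1}$. Finally $\Delta_w\star\Delta_\omega\cong\Delta_{w\omega}$. The lemma follows by induction on the number of factors.
\end{proof}

\begin{cor}
\label{cor:vanishing}
For $\scB,\scB'\in\BSCoh$, the complexes
\[
R\uHom(\scB,\scB')\qquad\text{and}\qquad R\uHom(\scB\star\scO,\scB'\star\scO)
\]
are concentrated in degree $0$. The first is a graded free $R$-module of finite rank.
\end{cor}

\begin{proof}
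For the appropriate duals $\scB'^\vee$ and ${}^\vee\scB'$ we have
\begin{equation}
\label{eqn:adjunction}
\begin{split}
R\uHom(\scB,\scB')&\cong R\uHom(\scB\star\scB'^\vee,\one),\\
R\uHom(\scB\star\scO,\scB'\star\scO)&\cong R\uHom({}^\vee\scB'\star\scB\star\scO,\scO),
\end{split}
\end{equation}
and the first isomorphism is $R$-linear. Now apply Lemma~\ref{lem:filtered} and Proposition~\ref{prop:orthogonality}.
\end{proof}

\section{Soergel bimodules}
\label{sec:bimod}

\subsection{Definitions}
\label{ss:abe}

We use the following variant of the category of~\cite{abe}. An object of $\sfA$ is a graded $R$-bimodule $M$, graded free of finite rank as a left module, with a decomposition into $Q$-subspaces
\[
Q\otimes_RM=\bigoplus_{w\in W}M_Q^w
\]
such that $mr=w(r)m$ for $m\in M^w_Q$ and $r\in R$. Here $W$ acts on $R$ through $\Wf$. Morphisms are morphisms of graded bimodules which respect the decompositions. The category $\sfA$ is monoidal for $\otimes_R$, with $(M\otimes_RM')_Q^w=\bigoplus_{xy=w}M^x_Q\otimes_QM'^{\,y}_Q$.

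Let $R_w$ be the left module $R$, with right action twisted by $w$, placed in the component $w$. For $s\in S$ set
\[
B_s=\{(f,g)\in R_e\oplus R_s\mid f\equiv g\bmod a_s\}\sh{1}.
\]
After inverting $2$ this is the usual bimodule $R\otimes_{R^s}R\sh{1}$. Let $\BSBim\subset\sfA$ be the strictly full monoidal subcategory generated by the $B_s$, the $R_\omega$ ($\omega\in\Omega$) and the $R_e\sh{n}$.

Similarly, an object of $\sfA_\sph$ is a graded free $R$-module $N$ of finite rank with a decomposition of $Q\otimes_RN$ indexed by $W/\Wf$. This is a module category over $\sfA$. Let $R_\sph$ be $R$ placed in the trivial coset, and let $\BSBim_\sph$ be the full subcategory of objects $M\otimes_RR_\sph$ with $M\in\BSBim$.

\subsection{Restriction to a Kostant stack}

Set
\[
\mathbf e=\sum_{s\in\Sf}v_{-\alpha_s},\qquad\bv^+=\bh\oplus\bigoplus_{\alpha>0}\Z v_\alpha,\qquad K=\mathbf e+\bv^+\subset\bv .
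\]
Consideration of heights shows that $K$ is stable under $\bU^+$. Let $2\rho^\vee$ be the sum of the positive coroots, and embed $\Gm$ in $\bG\times\Gm$ by $z\mapsto(2\rho^\vee(z)^{-1},z)$. This subgroup fixes $\mathbf e$ and normalizes $\bU^+$. We obtain a morphism of stacks
\[
\cK:=K/(\bU^+\rtimes\Gm)\to\cY .
\]

\begin{lem}
\label{lem:kostant}
The morphism $(u,h)\mapsto(u(\mathbf e+h),u\bB)$ identifies $\bU^+\times\bh$ with the derived fiber product $K\times_\bv\tbv$. Hence $\cK\times_\cY\cX\cong\bh/\Gm$.
\end{lem}

\begin{proof}
Up to the action of $\bU^+$, a geometric point of the fiber product has the form $(\xi,w\bB)$ with $\xi\in K\cap w\bv_\bB$. Then $w^{-1}(-\alpha_s)<0$ for all $s\in\Sf$, so $w=e$. The fiber product thus lies over the open cell, where by equivariance it is $\bU^+\times(K\times_\bv\bv_\bB)$. Since $\bv^++\bv_\bB=\bv$, the subschemes $K$ and $\bv_\bB$ meet transversally, along $\mathbf e+\bh$.
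\end{proof}

Base change along $\cK\to\cY$ therefore makes $\sfC$ act on $\QCoh(\bh/\Gm)$ by colimit-preserving functors which are linear over graded $\Z$-modules. Such functors are given by complexes of graded $R$-bimodules. We obtain an exact monoidal functor $\bbV$ from $\sfC$ to complexes of graded $R$-bimodules, and a compatible functor, also denoted $\bbV$, from $\sfM$ to complexes of graded $R$-modules.

Concretely, let $\kappa:\bh\to\tbv$ be given by $h\mapsto(\mathbf e+h,\bB)$. Then $\bbV=\kappa^*$ on $\sfM$ and $\bbV=\kappa^*p_{1*}$ on $\sfC$, with the right action of $R$ coming from $p_2$.

To define the decompositions we use regular semisimple elements in characteristic $0$. Let $\eta$ be the generic point of $\bh_{\mathbb Q}/\Wf$. Forget $\Gm$ and restrict to the fiber over $\eta$ of the Chevalley map $\bv_{\mathbb Q}\to\bh_{\mathbb Q}/\Wf$. Then $\tbv/\bG$ becomes $\Spec(Q)/\bT$. The stack $\St/\bG$ becomes a disjoint union of copies of $\Spec(Q)/\bT$, given by the points $(h,\bB,w\bB)$ with $h$ generic and $w\in\Wf$. On the $w$-th copy, the right action of $r\in R$ is the left action of $w(r)$.

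The restriction $\scF_\eta$ of $\scF\in\sfC$ thus has a functorial decomposition $\bigoplus_{x\in W}\scF_\eta^x$, where $\scF_\eta^{t_\lambda w}$ is the part of weight $\lambda$ on the $w$-th copy. If a sheaf has weight $\mu$ at $(h,\bB,w'\bB)$, then by equivariance it has weight $w(\mu)$ at $(h,w\bB,ww'\bB)$. Since $t_\lambda w\,t_\mu w'=t_{\lambda+w(\mu)}ww'$, it follows that
\[
(\scF\star\scF')_\eta^z=\bigoplus_{xy=z}\scF^x_\eta\star\scF'^{\,y}_\eta .
\]
For objects of $\sfM$ we attach the part of weight $\lambda$ to the coset $t_\lambda\Wf$, and the analogous formula holds. The construction of $\bbV$ commutes with this flat base change, which on modules is $Q\otimes_R(-)$. So $Q\otimes_R\bbV(\scF)$ inherits a decomposition.

Let $\sfC^\fr\subset\sfC$ and $\sfM^\fr\subset\sfM$ be the full subcategories of objects whose image under $\bbV$ is a graded free left module of finite rank, placed in degree $0$. They are stable under extensions and under convolution with $\sfC^\fr$. We have constructed a monoidal functor and a compatible module functor
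\[
\bbV:\sfC^\fr\to\sfA,\qquad\bbV:\sfM^\fr\to\sfA_\sph .
\]
They send distinguished triangles to short exact sequences which remain exact on each component of the decompositions.

\begin{lem}
\label{lem:images}
Every $\Delta$-filtered object belongs to $\sfC^\fr$. For $w\in W$ and $s\in S$ we have
\[
\bbV(\Delta_w)\cong R_w\sh{-|w|},\qquad\bbV(\scB_s)\cong B_s,\qquad\bbV(\scO)\cong R_\sph .
\]
\end{lem}

\begin{proof}
The last isomorphism is clear, and $\bbV(\scL_\lambda)\cong R_{t_\lambda}\sh{n}$ with $n=\langle\lambda,2\rho^\vee\rangle$.

Let $s\in\Sf$. Over $\kappa(\bh)$ we have $y=1$ in~\eqref{eqn:Ys}. This equation remains a nonzerodivisor and has no solution with $c_0=0$. Hence
\[
\bbV(\scB_s)=R[c]/\bigl(c(a_s-c)\bigr)\sh{1}.
\]
The generic components $c=0$ and $c=a_s$ have labels $e$ and $s$, and evaluation at these two values identifies the module with $B_s$. Likewise $\bbV(\nabla_s)\cong R_s\sh{1}$ and $\bbV(\Delta_s)\cong R_s\sh{-1}$.

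By monoidality $\bbV(\scI_b)\cong R_{\bar b}\sh{n(b)}$ for all $b\in\Br_W$, where $\bar b$ is the image of $b$ in $W$ and $n:\Br_W\to\Z$ is a homomorphism. We have $n(T_s)=1$ for all $s\in S$, by conjugation. For $\omega\in\Omega$, some power of $\omega$ is a translation by a weight orthogonal to all coroots, so $n(T_\omega)=0$. This proves the formula for $\Delta_w$, and with it the first claim. Finally, in the notation of~\eqref{eqn:affine-Bs} we have $y(a_{s'})=\pm a_s$, so that $R_y\otimes_RB_{s'}\otimes_RR_{y^{-1}}\cong B_s$.
\end{proof}

\subsection{Full faithfulness}

\begin{prop}
\label{prop:ff}
The functors $\bbV$ restrict to a monoidal equivalence $\BSCoh\simto\BSBim$ and to an equivalence $\BSCoh_\sph\simto\BSBim_\sph$. Both commute with $\sh{1}$ and are $R$-linear.
\end{prop}

\begin{proof}
Essential surjectivity follows from Lemma~\ref{lem:images}. A monoidal functor preserves duals, hence is compatible with the adjunctions~\eqref{eqn:adjunction}. By Lemma~\ref{lem:filtered}, it therefore suffices to prove that the maps
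\[
\uHom(\scF,\one)\to\uHom(\bbV\scF,R_e),\qquad
\uHom(\scF\star\scO,\scO)\to\uHom(\bbV(\scF\star\scO),R_\sph)
\]
are bijective when $\scF$ is $\Delta$-filtered.

Consider the first map. If $\scF=\Delta_w$, then by Proposition~\ref{prop:orthogonality} and Lemma~\ref{lem:images} both sides vanish for $w\neq e$, and the map is the identity of $R$ for $w=e$. Let $\scF'\to\scF\to\scF''\xrightarrow{[1]}$ be a triangle of $\Delta$-filtered objects such that the claim holds for $\scF'$ and $\scF''$. By Proposition~\ref{prop:orthogonality}, the sequence
\[
0\to\uHom(\scF'',\one)\to\uHom(\scF,\one)\to\uHom(\scF',\one)\to0
\]
is exact. It maps to the exact sequence
\[
0\to\uHom(\bbV\scF'',R_e)\to\uHom(\bbV\scF,R_e)\to\uHom(\bbV\scF',R_e),
\]
bijectively on the outer terms. Hence the last arrow is onto, and the five lemma gives the claim for $\scF$. The second map is treated by the same induction, using Proposition~\ref{prop:orthogonality}\eqref{it:orth2}.
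\end{proof}

\subsection{General reductive groups}
\label{ss:isogeny}

We now return to the original group $\bG$, and mark with a dot the data attached to the cover chosen in~\S\ref{ss:notation}. The kernel of the isogeny is diagonalizable, with character group $\dot\bX/\bX$, and acts trivially on $\St$ and $\tbv$. So $\dot\sfC$ and $\dot\sfM$ are graded by $\dot\bX/\bX$, compatibly with convolution, and their neutral components are $\sfC$ and $\sfM$.

Checking on generators, we see that the degree of $\scI_b$ is the image of $b$ in $\dot W/W=\dot\bX/\bX$. Hence the objects $\Delta_w$, $\nabla_w$ ($w\in W$) and $\scB_s$ ($s\in S$) lie in $\sfC$. Define $\BSCoh$, $\BSBim$ and their spherical variants as before, using only the elements of $\Omega\subset\dot\Omega$. Then Proposition~\ref{prop:orthogonality}, Corollary~\ref{cor:vanishing} and Proposition~\ref{prop:ff} hold for $\bG$, by restriction to full subcategories.

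\subsection{Parity complexes}
\label{ss:parity}

In this subsection $\bv=\bg^*$. Let $T\subset G$ be the maximal torus dual to $\bT$, so that $R=H^\bullet_T(\mathrm{pt},\Z)=H^\bullet_\Iw(\mathrm{pt},\Z)$ and the $a_\alpha$ are the roots of $G$. The $\Iw$-orbits and the $T$-fixed points are labelled by $W$ in $\Fl_G$, and by $W/\Wf$ in $\Gr_G$.

For $s\in S$, let $\scE_s$ be the constant sheaf $\bk[1]$ on the closure of the orbit of $s$, a projective line. For $\omega\in\Omega$, let $\scE_\omega$ be the skyscraper sheaf at $\omega$. Let $\BSPar(\bk)$ be the strictly full monoidal subcategory of $\Db_\Iw(\Fl_G,\bk)$ generated by these objects and their cohomological shifts. Let $\BSPar_\sph(\bk)$ be the full subcategory formed by their pushforwards to $\Gr_G$. We define
\[
\Dmix_\Iw(\Fl_G,\bk)=\Kb\Kar\,\BSPar(\bk),\qquad\Dmix_\Iw(\Gr_G,\bk)=\Kb\Kar\,\BSPar_\sph(\bk).
\]
The versions with subscript $(\Iw)$ are defined in the same way, inside the nonequivariant derived categories.

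The fibers of Bott--Samelson maps are paved by affine spaces. So the $*$- and $!$-restrictions of any of these complexes to orbits are sums of shifts of the constant sheaf, all of the same parity. This has the following standard consequences (see~\cite[\S\S 2 and 4.1]{jmw} and~\cite[\S 2]{mr}).
\begin{enumerate}
\item[(P1)] Over $\Z$, the graded $\Hom$-spaces in both categories are free over $R$. Those over $\bk$ are obtained from them by applying $\bk\otimes_\Z(-)$, and the nonequivariant ones by applying $\bk\otimes_R(-)$.
\item[(P2)] Over $\Z$, the equivariant cohomology $\bbH(\scE)$ of an object is graded free of finite rank over $R$. It surjects onto the equivariant cohomology of the stalk of $\scE$ at the base point, which is also free.
\end{enumerate}

The next statement is essentially known (compare~\cite{ginzburg}, \cite[Part~III]{rw} and~\cite{abe}). We include the argument since we impose no condition on the root datum.

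\begin{prop}
\label{prop:parity}
Equivariant cohomology gives a monoidal equivalence $\BSPar(\Z)\simto\BSBim$ and an equivalence $\BSPar_\sph(\Z)\simto\BSBim_\sph$. Both are $R$-linear and take $[1]$ to $\sh{1}$.
\end{prop}

\begin{proof}
As the cohomology of a complex on $\Iw\backslash\mathrm LG/\Iw$, the group $\bbH(\scE)$ is an $R$-bimodule. The localization theorem decomposes $Q\otimes_R\bbH(\scE)$ according to the fixed points, which makes $\bbH(\scE)$ an object of $\sfA$.

The convolution stack is the fiber product of two copies of $\Iw\backslash\mathrm LG/\Iw$ over $\mathrm{pt}/\Iw$. By freeness, the K\"unneth map $\bbH(\scE)\otimes_R\bbH(\scE')\to\bbH(\scE\star\scE')$ is an isomorphism. It respects the decompositions, because the fixed point $(x,y)$ of the convolution space maps to $xy$. So $\bbH$ is monoidal, and in the same way cohomology on $\Gr_G$ is a module functor. We have $\bbH(\scE_\omega)=R_\omega$. We also have $\bbH(\scE_s)\cong B_s$, since $T$ acts on the corresponding line with weight $\pm a_s$. This proves essential surjectivity.

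Each $\scE_s$ is its own dual for convolution, and each $\scE_\omega$ is invertible. It therefore suffices to check full faithfulness on morphisms to the skyscraper sheaf $\delta$ at the base point. Let $L$ be the equivariant cohomology of the stalk of $\scE$ at this point. By adjunction and parity, $\Hom^\bullet(\scE,\delta)=\Hom_R(L,R)$. On the other hand, morphisms from $\bbH(\scE)$ to $R_e$ (or to $R_\sph$) are the linear forms on the image of $\bbH(\scE)$ in the component of the base point. By (P2), this image is $L$.
\end{proof}

\section{Equivalences}
\label{sec:equiv}

\subsection{Extension of scalars}

Let $A$ be a noetherian commutative $R$-algebra of finite global dimension. We consider two settings at once. In the \emph{graded} setting, $A$ is a graded $R$-algebra and $\mathbf H=\bG\times\Gm$. In the \emph{ungraded} setting, $\mathbf H=\bG$. Set
\[
\sfC_A=\Db\Coh^{\mathbf H}(\Spec(A)\times_\bh\St),\qquad\sfM_A=\Db\Coh^{\mathbf H}(\Spec(A)\times_\bh\tbv).
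\]
The schemes $\St$ and $\tbv$ are flat over $\bh$, and $R$ has finite global dimension. Hence pullback defines functors $\scF\mapsto\scF_A$ from $\sfC$ to $\sfC_A$ and from $\sfM$ to $\sfM_A$.

Let $A\otimes_R\BSCoh$ be the category with the same objects as $\BSCoh$ and with morphism spaces $A\otimes_R\uHom(\scB,\scB')$; in the graded setting we keep only their components of degree $0$. We define $A\otimes_R\BSCoh_\sph$ similarly.

\begin{prop}
\label{prop:realization}
Pullback induces an equivalence of triangulated categories
\[
\Kb\Kar(A\otimes_R\BSCoh)\simto\sfC_A .
\]
If $\bv=\bg^*$, it also induces an equivalence $\Kb\Kar(A\otimes_R\BSCoh_\sph)\simto\sfM_A$.
\end{prop}

The proof of generation follows the outline of~\cite[\S 7.4]{br}, and needs two lemmas.

\begin{lem}
\label{lem:stratum}
For $w\in\Wf$, the category $\Db\Coh^{\mathbf H}(\Spec(A)\times_\bh\St_w)$ is generated as a thick subcategory by the line bundles $p_1^*\scO(\lambda)$, $\lambda\in\bX$ (and their grading shifts, in the graded setting).
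\end{lem}

\begin{proof}
This is the bounded derived category of finitely generated $\bB_w$-equivariant (graded) modules over $E=A\otimes_R\scO(\bv_\bB\cap w\bv_\bB)$. The ring $E$ is a polynomial ring over $A$ on generators of weights $>0$. For an object $M$, the $\bT$-equivariant complex $M'=A\otimes_EM$ is bounded with finitely generated cohomology, so it has finitely many weights. We argue by induction on their number.

Let $J$ be the ideal of the polynomial generators. The $J$-adic filtration shows that each $M_\mu$ has a finite filtration with subquotients $(M'\otimes_AJ^n/J^{n+1})_\mu$. In particular $M=0$ if $M'=0$. Otherwise, let $\lambda$ be a minimal weight of $M'$. Then $M$ has no weight $<\lambda$, and $M_\lambda\cong M'_\lambda$. By Lemma~\ref{lem:B-coh} we have $R\Gamma(\bB_w,M\otimes\Z_{-\lambda})\cong M_\lambda$, so adjunction gives an equivariant morphism
\[
(E\otimes\Z_\lambda)\otimes_AM_\lambda\to M,
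\]
where $M_\lambda$ is viewed as a complex of (graded) $A$-modules. This complex is perfect, so the source lies in the thick subcategory under consideration. The image of the cone under $A\otimes_E(-)$ has the same weights as $M'$, except $\lambda$.
\end{proof}

Choose a total order $\preceq$ on $\Wf$ refining the Bruhat order. Then $\St_{\succeq w}=\bigcup_{x\succeq w}\St_x$ is open in $\St$, and $\St_w$ is closed in it.

\begin{lem}
\label{lem:open-stratum}
If $s_1\cdots s_n$ is a reduced expression for $w\in\Wf$, the restriction of $\scB_{s_1}\star\cdots\star\scB_{s_n}$ to $\St_{\succeq w}$ is $\scO_{\St_w}\sh{n}$.
\end{lem}

\begin{proof}
Up to the shift $\sh{n}$, the product is the pushforward of the structure sheaf of the derived scheme $Y=Y_{s_1}\times_{\tbv}\cdots\times_{\tbv}Y_{s_n}$. One obtains $Y$ from $\tbv$ by passing $n$ times to the derived zero locus of a section of a line bundle on a $\bbP^1$-bundle. So $Y$ is quasi-smooth, of virtual dimension $\dim\tbv$.

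The underlying classical scheme classifies galleries of Borel subgroups of type $(s_1,\dots,s_n)$, together with a vector lying in all the corresponding translates of $\bv_\bB$. Over $\St_{\succeq w}$ the gallery is minimal and determined by its ends. Moreover $\bigcap_{i=0}^ns_1\cdots s_i\bv_\bB=\bv_\bB\cap w\bv_\bB$. Hence over $\St_{\succeq w}$ this classical scheme is $\St_w$. It has the expected dimension, so $Y$ is classical there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realization}]
The $R$-module $A$ has a finite projective resolution, and morphisms from a bounded coherent complex commute with uniformly bounded direct sums. By adjunction, for $\scF,\scG$ in $\sfC$ or in $\sfM$ we therefore have
\[
R\Hom(\scF_A,\scG_A)\cong A\otimes_RR\uHom(\scF,\scG),
\]
where in the graded setting we take the component of degree $0$ on the right. For objects of $\BSCoh$ or $\BSCoh_\sph$, the complex $R\uHom(\scF,\scG)$ is a free $R$-module placed in degree $0$. This is Corollary~\ref{cor:vanishing}, except for freeness in the spherical case, which follows from Propositions~\ref{prop:ff} and~\ref{prop:parity} and from (P1).

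Thus $\mathsf S=\Kar(A\otimes_R\BSCoh)$ is a full subcategory of $\sfC_A$ with no extensions in nonzero degrees. In the $\infty$-categorical enhancement it has discrete mapping spaces, so it is an ordinary category. By~\cite[\S 3.4]{lmrsw}, the forgetful functor from small idempotent complete stable $\infty$-categories to additive ones has a symmetric monoidal left adjoint, which on ordinary categories is $\Kb$. The inclusion of $\mathsf S$ therefore extends to an exact functor $\Kb\mathsf S\to\sfC_A$. By d\'evissage it is fully faithful. Its essential image $\sfT$ is thick, because $\Kb\mathsf S$ is idempotent complete.

The triangulated subcategory of $\sfC$ generated by $\BSCoh$ is monoidal. By~\eqref{eqn:triangles} it contains all $\Delta_w$ and $\nabla_w$, hence all $\scL_\lambda$. So $\sfT$ contains the objects
\begin{equation}
\label{eqn:generators}
(\scL_\lambda\star\scB_{s_1}\star\cdots\star\scB_{s_n}\sh{m})_A .
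\end{equation}
We show by induction on $w$ that $\sfT$ contains every complex supported on the strata indexed by $x\preceq w$; here all schemes are base changed to $A$. By induction, $\sfT$ contains the kernel of restriction to $\St_{\succeq w}$. This restriction is a Verdier quotient functor (see the remark after~\cite[Lemma~2.12]{arinkin-bezrukavnikov}). So it suffices to check that the image of $\sfT$, which is thick, contains the complexes supported set-theoretically on $\St_w$. These are generated by pushforwards from $\St_w$. By Lemmas~\ref{lem:stratum} and~\ref{lem:open-stratum}, they are therefore generated by restrictions of objects~\eqref{eqn:generators}. Hence $\sfT=\sfC_A$.

The argument for $\sfM_A$ is the same. Here generation follows from Lemma~\ref{lem:stratum} for $w=e$, since $\scO(\lambda)=\scL_\lambda\star\scO$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{thm}
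\label{thm:bimodules}
For either choice of $\bv$, and any noetherian commutative ring $\bk$ of finite global dimension, there is an equivalence of monoidal triangulated categories
\[
\Kb\Kar(\bk\otimes_\Z\BSBim)\simto\Db\Coh^{\bG\times\Gm}(\St_\bk)
\]
which commutes with $\sh{1}$ and sends $B_s$ and $R_\omega$ to the pullbacks of $\scB_s$ and $\Delta_\omega$.
\end{thm}

\begin{proof}
Combine Proposition~\ref{prop:ff} with Proposition~\ref{prop:realization}, applied in the graded setting to $A=\bk\otimes_\Z R$. Here pullback is base change along $\cY_\bk\to\cY$, so it is monoidal, and so is the inclusion of $\mathsf S$ in $\sfC_A$. Since the left adjoint $\Kb$ is symmetric monoidal, the adjunction lifts to algebra objects. Hence $\Kb\mathsf S\to\sfC_A$ is monoidal.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:variants}]
Take $\bv=\bg^*$. By Proposition~\ref{prop:parity} and (P1) we have a monoidal equivalence $\BSPar(\bk)\cong\bk\otimes_\Z\BSBim$. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:bimodules}.

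By Propositions~\ref{prop:ff} and~\ref{prop:parity} and (P1), the three mixed categories in Theorem~\ref{thm:variants} are obtained by applying $\Kb\Kar$ to
\[
\bk\otimes_R\BSCoh,\qquad(\bk\otimes_\Z R)\otimes_R\BSCoh_\sph,\qquad\bk\otimes_R\BSCoh_\sph
\]
respectively. The fibers of $\St$ and $\tbg$ over $0\in\bh$ are $\St'$ and $\tcN$, so Proposition~\ref{prop:realization} finishes the proof.
\end{proof}

\begin{rmk}
By Proposition~\ref{prop:orthogonality}, the morphism $\scB_s\to\one\sh{1}$ of~\eqref{eqn:triangles} generates $\uHom(\scB_s,\one)$. So Theorem~\ref{thm:main} matches the mixed standard object attached to $s$ with $\Delta_s$. By monoidality it matches the standard and costandard objects attached to any $w\in W$ with $\Delta_w$ and $\nabla_w$. In particular, for dominant $\lambda$ the costandard object attached to $t_\lambda$ corresponds to $\scO(\lambda)$ on the diagonal.
\end{rmk}

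\subsection{Forgetting the grading}
\label{ss:degrading}

We finally explain how~\eqref{eqn:br} follows. In view of~\cite{br,dt} we claim no novelty for the statement below; it shows in what sense our equivalence refines~\eqref{eqn:br}.

Let $\bv=\bg^*$, and let $\bk$ be an algebraic closure of $\mathbb F_\ell$ with $\ell$ odd. Our $\bG_\bk$ plays the role of the group denoted $\bG^{(1)}$ in~\cite{br}. We assume the following.
\begin{enumerate}
\item The derived subgroup of $\bG$ is simply connected, and $\bX/\Z\fR$ has no $\ell$-torsion.
\item\label{it:log} There is an equivariant morphism $\bG_\bk\to\bg^*_\bk$ which sends $e$ to $0$ and is \'etale at $e$.
\item For each simple factor of $G$, we have $\ell>n$ in type $\mathbf B_n$; $\ell>3$ in types $\mathbf E_6$, $\mathbf F_4$ and $\mathbf G_2$; $\ell>19$ in type $\mathbf E_7$; and $\ell>31$ in type $\mathbf E_8$.
\end{enumerate}
These conditions are implied by those listed in~\cite[\S 9.5]{br}. Let $R^\wedge$ be the completion of $R_\bk=\bk\otimes_\Z R$ at the origin, so that $\St^\wedge=\Spec(R^\wedge)\times_\bh\St$. The category $\sfD^\wedge_{\Iwu,\Iwu}$ is defined with \'etale sheaves, for the form of $G$ over an algebraically closed field of positive characteristic different from $\ell$.

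\begin{cor}
Under these assumptions there is a monoidal equivalence $\sfD^\wedge_{\Iwu,\Iwu}\cong\Db\Coh^{\bG}(\St^\wedge)$.
\end{cor}

\begin{proof}
By~\cite[(6.11), Theorem~11.2 and Section~3]{br-pt2}, $\sfD^\wedge_{\Iwu,\Iwu}$ is monoidally equivalent to $\Kb\Kar(\mathsf B^\wedge)$. Here $\mathsf B^\wedge$ is the ungraded analogue of $\BSBim$ over the completed local ring of $\bT_\bk$ at $e$. Restricting the morphism in~\eqref{it:log} to $\bT$-fixed points identifies this ring with $R^\wedge$, equivariantly for $\Wf$.

Morphisms in such a category of bimodules are exactly the left linear maps which preserve the decompositions. Their formation therefore commutes with the flat extension $R_\bk\to R^\wedge$. Since $\ell$ is odd, the $a_\alpha$ are nonzero in $R_\bk$, and the proof of Proposition~\ref{prop:parity} applies over $\bk$. Hence
\[
\mathsf B^\wedge\cong R^\wedge\otimes_{R_\bk}\BSPar(\bk)\cong R^\wedge\otimes_R\BSCoh .
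\]
We conclude by Proposition~\ref{prop:realization} in the ungraded setting. The ring $R^\wedge$ is obtained from $R_\bk$ by base change to the completion of $R_\bk^{\Wf}=\scO(\bg_\bk^*)^{\bG}$. So these identifications and the pullback functor are monoidal, and so is the resulting equivalence, as in the proof of Theorem~\ref{thm:bimodules}.
\end{proof}

\end{document}
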